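\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Def}{\operatorname{def}}
\newcommand{\cZ}{\mathcal{Z}}
\swapnumbers
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem*{propA}{Proposition A}
\newtheorem*{propB}{Proposition B}
\newtheorem*{propC}{Proposition C}

\begin{document}

\title[Stability of measure rigidity]{Stability in total variation of measure rigidity for semisimple groups on homogeneous spaces.}
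\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a probability measure on a congruence quotient $G/\Gamma$ which is $\epsilon$-almost invariant in total variation under a semisimple subgroup $H$ is within $O(\epsilon)$, in total variation, of an invariant measure. We assume that $H$ acts irreducibly on $\g/\h$, but not that it has property (T). The proof applies the shearing argument to tangent measures, and then uses a spectral gap.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction.}

\subsection{The question.}
Let $G$ be a connected real Lie group, $\Gamma$ a lattice in $G$, and $H\subset G$ a semisimple subgroup generated by unipotent elements. By Ratner's theorem \cite{Ratner}, every $H$-invariant probability measure on $X=G/\Gamma$ is an average of Haar measures on closed orbits of intermediate groups. We ask whether this classification is stable:
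\begin{multline}\label{question}
\mbox{If a measure on $X$ is almost $H$-invariant in total variation,}\\
\mbox{is it close in total variation to an $H$-invariant measure?}
\end{multline}

If $H$ has property (T) the answer is yes for every action, because the square root of the measure is an almost invariant vector in a unitary representation. So the question concerns groups such as $\SL_2(\R)$, $\SO(n,1)$ and $\SU(n,1)$. For these it contains three well-studied problems.

For absolutely continuous measures it asks for a spectral gap in $L^2(X)$. For measures on closed orbits it asks for a gap that is uniform over those orbits, that is, for a form of Selberg's theorem or of property $(\tau)$. For measures on a single non-closed orbit it asks for a gap in the critical exponents of stabilizers, as in the work of Solan \cite{Solan}.

There remain the singular measures that charge no orbit, such as fractal measures and Riesz products. We know of no earlier result on \eqref{question} for them, and we have not seen \eqref{question} posed in print in this generality. We show, under the assumptions below, that such a measure is never close to being invariant. This answers \eqref{question} for congruence lattices, with a linear rate.

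\subsection{Standing assumptions.}\label{assumptions}
Throughout, we assume that:
\begin{enumerate}
\item $H$ is connected and semisimple, with finite center and no compact factors;
\item $\g=\h\oplus V$, where $V$ is an irreducible and nontrivial $\Ad(H)$-module.
\end{enumerate}
Examples:
\begin{enumerate}
\item $H=\SL_2(\R)$ in $G=\SL_2(\C)$, and more generally $\SO(n,1)^0$ in $\SO(n+1,1)^0$ for $n\geq2$. This is the setting of geodesic hypersurfaces.
\item $H=\SO(n,1)^0$ in $G=\SL_{n+1}(\R)$ for $n\geq 2$. This is the setting of the Oppenheim conjecture.
\item $H$ simple and diagonally embedded in $G=H\times H$. This is the setting of joinings.
\end{enumerate}

Let $\Omega$ be the unit ball of a fixed left-invariant Riemannian metric on $H$. Integrals over $\Omega$ are taken with respect to the normalized Haar measure of $\Omega$. The {\em defect} of a finite Borel measure $\mu$ on $X$ is
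$$\Def(\mu)=\int_\Omega\|h\mu-\mu\|\,dh,$$
where $\|\cdot\|$ is the total variation norm. We write $\bar m$ for the $G$-invariant probability measure on $X$.

\begin{thm}\label{thm:main}
Let $G,H$ be as in \S\ref{assumptions}. Suppose that $G$ is the identity component of the group of real points of a semisimple $\Q$-group, and that $\Gamma$ is a congruence lattice.

There is a constant $C$, depending only on $G$ and $H$, with the following property. For every Borel probability measure $\mu$ on $X$ there is an $H$-invariant probability measure $\mu'$ with
$$\|\mu-\mu'\|\leq C\Def(\mu).$$
One may take for $\mu'$ a countable convex combination of $\bar m$ and of invariant measures on $H$-orbits of finite volume.
\end{thm}

Some comments are in order.
\begin{itemize}
\item The linear rate is best possible, since $\Def(\mu)\leq2\|\mu-\mu'\|$ for every invariant $\mu'$. The case $\Def(\mu)=0$ is Ratner's theorem for these pairs $(G,H)$; the proof does not use that theorem.
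\item The statement is false for a unipotent flow in place of $H$. A long piece of a non-periodic trajectory carries an almost invariant measure, and this measure is singular to every invariant one.
\item In the third example, take congruence lattices $\Gamma_1,\Gamma_2$ in two non-isomorphic $\Q$-forms of $\SL_2(\R)$. There are no orbits of finite volume. So every almost invariant measure on $H/\Gamma_1\times H/\Gamma_2$ is close in total variation to the product measure.
\end{itemize}

Arithmetic enters only through spectral gaps. Say that a unitary representation of $H$ has {\em gap} $\lambda>0$ if
\begin{equation}\label{gap}
\int_\Omega\|h\xi-\xi\|^2\,dh\geq\lambda\|\xi\|^2\quad\mbox{for all vectors }\xi.
\end{equation}
Write $H_x$ for the stabilizer of $x\in X$, and $L^2_0$ for the orthogonal complement of the constant functions. On a space of infinite volume, $L^2_0$ means $L^2$. Consider the conditions:
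\begin{itemize}
\item[(G1)] $L^2_0(X)$ has gap $\lambda$;
\item[(G2)] $L^2_0(H/H_x)$ has gap $\lambda$ for every $x\in X$.
\end{itemize}

\begin{thm}\label{thm:general}
Let $G,H$ be as in \S\ref{assumptions}, and let $\Gamma$ be any lattice satisfying {\rm(G1)}. There is a constant $C$, depending only on $G$, $H$ and $\lambda$, so that
$$\|\mu-\bar m\|\leq C\Def(\mu)$$
for every probability measure $\mu$ which gives measure zero to each $H$-orbit. If {\rm(G2)} also holds, then so does the conclusion of Theorem \ref{thm:main}, with a constant depending only on $G$, $H$ and $\lambda$.
\end{thm}

Condition (G2) cannot be dropped. If it fails for every $\lambda$, Cheeger's inequality gives subsets of orbits, each of finite measure and at most half the volume of its orbit, whose normalized measures have arbitrarily small defect. These measures are at distance at least $1$ from every invariant probability measure.

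\begin{cor}\label{cor}
\begin{enumerate}
\item Assume {\rm(G1)} and {\rm(G2)}. There is $\lambda'>0$ so that, for every $H$-quasi-invariant probability measure $\mu$ on $X$, the Koopman representation on $L^2(\mu)$ has gap $\lambda'$ on the orthogonal complement of its invariant vectors.
\item The conclusion of Theorem \ref{thm:main} holds for $H=\SL_2(\R)$ and every non-arithmetic lattice $\Gamma\subset\SL_2(\C)$, with $C$ depending on $\Gamma$.
\end{enumerate}
\end{cor}

\subsection{Plan of the proof.}
For a group of isometries there would be little to prove. One would smooth $\mu$ at a small scale, which does not increase the defect, and apply the spectral gap. Here $H$ distorts small balls, so smoothing may destroy almost invariance. It does no harm at those points and scales where $\mu$ resembles Lebesgue measure. The task is to find enough of these.

We magnify $\mu$ around a random point, and obtain in the limit a random measure on $\g$ whose law is exactly $H$-invariant. There are three steps.
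\begin{enumerate}
\item (Transversal dimension). If $\mu$ charges no orbit, it has positive dimension transverse to $H$ on a large set. Otherwise we could construct an almost invariant measure on $\mathbb{P}(V)$.
\item (Shearing). The random measure therefore sees points arbitrarily close to the origin and off $\h$. Their polynomial divergence makes part of its law invariant under all translations, and a further magnification produces Lebesgue measure.
\item (Spectral gap). Smoothing the corresponding part of $\mu$ gives almost invariant densities. If $\mu$ is singular, they concentrate on sets of small volume, contradicting (G1).
\end{enumerate}

\subsection{Contents of the paper.}
We begin in \S\ref{sec:class} with step (2), which is a self-contained statement about random measures on $\g$. Notation on $X$ is set up in \S\ref{sec:notation}. In \S\ref{sec:outline} we state three propositions and show that they exclude singular measures. They are proved in \S\ref{sec:limit}, \S\ref{sec:dim} and \S\ref{sec:gap}. The theorems and the corollary are deduced in \S\ref{sec:final}.

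\subsection{Relation to earlier work.}
\subsubsection{Shearing.} The passage from nearby generic points to extra invariance is a basic step in Ratner's work \cite{Ratner}. For semisimple groups there are short versions in \cite{Einsiedler} and \cite[\S2]{EMV}. Section \ref{sec:class} adapts that argument to a space of measures.

\subsubsection{Almost invariance.} Einsiedler, Margulis and Venkatesh \cite{EMV} study almost invariance tested against smooth functions, in order to equidistribute closed orbits. We quote from their paper the uniform gaps (G1) and (G2) for congruence lattices, which rest on property $(\tau)$ \cite{Clozel}. Equidistribution theorems, such as that of Lindenstrauss, Mohammadi and Wang \cite{LMW}, also have conclusions in the weak topology. They do not distinguish $\bar m$ from a singular measure that approximates it.

Solan \cite{Solan} obtains invariance of weak limits from nearly full leafwise dimension, and uses it to prove the critical exponent gap for $\SL_2(\R)\subset\SL_2(\C)$. Gekhtman, Machado, Solan and Yifrach \cite{GMSY} develop a structure theory of almost stationary measures for groups of higher rank. For isometric actions with a spectral gap, Slutsky \cite{Slutsky} shows that invariant finitely additive measures on the Borel sets vanish on null sets.

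\subsubsection{Tangent measures.} Tangent measures were introduced by Preiss \cite{Preiss}. That their distributions have a Palm property is due to M\"orters and Preiss \cite{MP}; see also Hochman \cite{Hochman}. We need only an inequality of this type, and we prove it directly.

\subsection{What is not proved.}
The constant $C$ comes from a compactness argument and is not explicit. If $V$ is reducible, step (2) gives invariance only under a submodule of $V$, and we do not treat that case. For arithmetic lattices that are not congruence we do not know (G2), so we obtain only the first part of Theorem \ref{thm:general}.

\section{A classification of invariant random measures.}\label{sec:class}

\subsection{Setup.}
Put $k=\dim H$ and $D=\dim G$. Fix a Euclidean norm on $\g$ with $\h\perp V$, and let $\Leb$, or $dw$, be its Lebesgue measure. Let $B_t$ be the closed ball of radius $t$ in $\g$, and $V_t=B_t\cap V$. We write $hw$ for $\Ad(h)w$.

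Let $\varphi$ be the multiple of $(1+|w|)^{-D-1}$ with integral one. For a signed measure $M$ on $\g$ put $\|M\|_\varphi=\int\varphi\,d|M|$. If $M$ is positive and $0<\|M\|_\varphi<\infty$, put $[M]=M/\|M\|_\varphi$. Let $\cZ$ be the set of positive measures $\nu$ with $\|\nu\|_\varphi=1$. The map $\nu\mapsto\varphi\nu$ identifies $\cZ$ with the space of probability measures on $\g$. We give $\cZ$ the corresponding weak topology and bounded Lipschitz metric, so that $\dist(\nu,\nu')\leq\|\nu-\nu'\|_\varphi$.

For an invertible affine map $g$ of $\g$, the ratio $\varphi(gw)/\varphi(w)$ is bounded above and below, locally uniformly in $g$. Hence $g\nu=[g_*\nu]$ defines a continuous action of the affine group on $\cZ$, which fixes $\Leb$. Write $T_w$ for the action of $w'\mapsto w'-w$, and $S_R$ for that of $w'\mapsto Rw'$. Note that $hT_w=T_{hw}h$.

Call a probability measure $P$ on $\cZ$ {\em admissible} if:
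\begin{itemize}
\item[(P1)] $P$-almost every $\nu$ is invariant under translations by $\h$;
\item[(P2)] $P$ is $H$-invariant;
\item[(P3)] there is $C$ so that, for all $0<t\leq R$ and all Borel $F\geq0$ on $\cZ$,
$$\int\frac1{\nu(B_t)}\int_{B_R}F(T_w\nu)\,d\nu(w)\,dP(\nu)\leq C(R/t)^D\int F\,dP.$$
\end{itemize}
In (P3) we read $0/0$ as $0$. Taking $F=1$ and $R$ large shows that $\nu(B_t)>0$ almost surely.

\begin{prop}\label{prop:class}
Let $P$ be admissible, and suppose that $\nu(\h)=0$ with positive probability. Then, with positive probability, $S_R\nu\to\Leb$ as $R\to\infty$.
\end{prop}

\subsection{Generic measures.}
Choose a one-parameter unipotent subgroup $u_t$ of $H$ with nontrivial projection to every simple factor. By the Mautner phenomenon \cite{Moore}, the $u_t$-invariant vectors of $L^2(P)$ are $H$-invariant. So the ergodic decomposition $P=\int P_\nu\,dP(\nu)$ for $u_t$ has $H$-invariant components. By Birkhoff's theorem, for almost every $\nu$,
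\begin{equation}\label{birkhoff}
A_T\nu:=\frac1T\int_0^T\delta_{u_t\nu}\,dt\longrightarrow P_\nu\quad\mbox{weakly, as }T\to\infty.
\end{equation}
By Egorov's theorem there is a Borel set $E\subset\cZ$, of measure as close to $1$ as we please, on which \eqref{birkhoff} holds uniformly in the bounded Lipschitz metric. We may assume that, for $\nu\in E$, the law $P_\nu$ is $H$-invariant, and both $\nu$ and $P_\nu$-almost every measure are $\h$-invariant.

\subsection{Nearby generic measures.}
Let $b_j(\nu)$ be the proportion of the $\nu$-mass of $B_{1/j}$ carried by those $w$ with $T_w\nu\notin E$. By (P3) and Fatou's lemma,
$$\int\liminf_j b_j\,dP\leq C\,P(\cZ\setminus E).$$
If $E$ is large enough, there is therefore a set $E'\subset E$ of positive measure on which $\nu(\h)=0$ and $\liminf b_j(\nu)<1$.

For $\nu\in E'$ there are arbitrarily small $w\notin\h$ with $T_w\nu\in E$. Since $\nu$ is $\h$-invariant, we may replace $w$ by its component in $V$. We obtain
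\begin{equation}\label{nearby}
v_j\in V\setminus\{0\},\qquad v_j\to0,\qquad\nu_j:=T_{v_j}\nu\in E.
\end{equation}

\subsection{Shearing.}
\begin{lem}\label{shear}
For $\nu\in E'$, the law $P_\nu$ is invariant under $T_w$ for every $w\in\g$.
\end{lem}

\begin{proof}
We first find $w\in V\setminus\{0\}$ for which $T_wP_\nu$ is $H$-invariant. With $v_j,\nu_j$ as in \eqref{nearby}, we have $u_t\nu_j=T_{u_tv_j}u_t\nu$. If some $v_j$ is fixed by $u_t$, then $P_{\nu_j}=T_{v_j}P_\nu$, and we take $w=v_j$.

Otherwise each $t\mapsto u_tv_j$ is a nonconstant polynomial of degree at most $D$. For large $j$, let $t_j$ be the first positive time at which it has norm $1$. Then $t_j\to\infty$. The polynomials $q_j(\sigma)=u_{\sigma t_j}v_j$ are bounded by $1$ on $[0,1]$. Along a subsequence they converge uniformly there to a polynomial $q$ with $|q(1)|=1$.

Let $\sigma$ be uniform on $[0,1]$. By \eqref{birkhoff}, applied at the times $st_j$ for $0<s\leq1$, the law of $(\sigma,u_{\sigma t_j}\nu)$ tends to $d\sigma\times P_\nu$. Hence, for each such $s$,
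$$A_{st_j}\nu_j\longrightarrow\frac1s\int_0^sT_{q(\sigma)}P_\nu\,d\sigma.$$
Since $\nu_j\in E$, the distance from $A_{st_j}\nu_j$ to the $H$-invariant law $P_{\nu_j}$ tends to zero. So the right side is $H$-invariant for every $s$. The integrand is continuous in $\sigma$, so $T_{q(1)}P_\nu$ is $H$-invariant. We take $w=q(1)$.

Now $T_wP_\nu=hT_wP_\nu=T_{hw}P_\nu$ for all $h\in H$. Thus the group $\{v\in V:T_vP_\nu=P_\nu\}$, which is closed and $H$-invariant, contains the connected set $\{hw-w:h\in H\}$. This set is not $\{0\}$, because $V$ has no nonzero fixed vectors. The identity component of the group is then a nonzero submodule, and so equals $V$. Invariance under $\h$ holds by the choice of $E$.
\end{proof}

\subsection{End of the proof.}
Let $\mathcal D$ be the set of $\nu\in\cZ$ such that the image of $R^D\nu$ under $w\mapsto Rw$ converges vaguely, as $R\to\infty$, to $a(\nu)\Leb$ with $0\leq a(\nu)<\infty$. By Lebesgue's differentiation theorem, every $\nu$ satisfies $T_w\nu\in\mathcal D$ for Lebesgue-almost every $w$. By Fubini's theorem, a translation-invariant law gives $\mathcal D$ full measure. Lemma \ref{shear} therefore gives $P(\mathcal D)\geq P(E')>0$.

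By (P3) with $F=1$ and Fatou's lemma, $\liminf_{t\to0}t^D/\nu(B_t)<\infty$ almost surely. So $a(\nu)>0$ almost surely on $\mathcal D$. Finally, for $\nu\in\mathcal D$ we have $\nu(B_t)=O(t^D)$ for $t\leq 1$, whence
$$R^D\int_{|Rw|>R'}\varphi(Rw)\,d\nu(w)=O(1/R'+1/R).$$
So the vague convergence is convergence in $\cZ$. This proves Proposition \ref{prop:class}. \qed

\section{Notation and preliminary facts.}\label{sec:notation}

From now on, $C$ denotes a constant depending only on $G$ and $H$, which may change from line to line. Further dependence is shown by subscripts. Let $|h|$ be the distance from $h\in H$ to the identity, and $O_t=\{h:|h|\leq t\}$, so that $\Omega=O_1$. We write $\vol$ for Haar measure on $H$. Let $m$ be the multiple of $\bar m$ induced by the Haar measure of $G$ that agrees with $dw$ at the identity.

\subsection{Subadditivity.}
If $\ell\geq0$ is a measurable function on $H$ with $\ell(hh')\leq\ell(h)+\ell(h')$, then
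\begin{equation}\label{subadd}
\ell(h)\leq C(1+|h|)\int_\Omega\ell.
\end{equation}
For $h\in O_{1/2}$ this follows by averaging $\ell(h)\leq\ell(hg^{-1})+\ell(g)$ over $g\in O_{1/2}$. A general $h$ is a product of at most $2|h|+1$ such elements. We apply this to $\|h\mu-\mu\|$ and to $\|h\xi-\xi\|$.

\subsection{Tame measures.}\label{tame}
Fix $c$ so large that $(1+|h|)e^{-c|h|}$ is integrable on $H$, and let $\omega$ be the probability density proportional to $e^{-c|h|}$. Call $\mu$ {\em tame} if $h\mu\leq e^{c|h|}\mu$ for all $h\in H$. For tame $\mu$ put $\rho_h=d(h^{-1}\mu)/d\mu$; it lies between $e^{-c|h|}$ and $e^{c|h|}$.

For any probability measure $\mu$, the convolution $\omega*\mu$ is tame. By \eqref{subadd},
\begin{equation}\label{smoothing}
\|\omega*\mu-\mu\|\leq C\Def(\mu),\qquad\Def(\omega*\mu)\leq C\Def(\mu).
\end{equation}

Call $\mu$ {\em diffuse} if it gives measure zero to every $H$-orbit, and {\em singular} if $\mu\perp m$. If $\mu$ is diffuse, so is $\omega*\mu$. Every finite measure is uniquely the sum of a measure carried by countably many orbits, an absolutely continuous measure, and a diffuse singular measure. This decomposition is linear and commutes with $H$, and measures of different types are mutually singular. Hence the defect of $\mu$ is the sum of the defects of its parts, and the parts of a tame measure are tame.

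\subsection{Local measures.}
Fix $r_0>0$ so small that on $B_{4r_0}$ there is a smooth product $w*w'$ with $\exp(w*w')=\exp(w)\exp(w')$. Then
\begin{equation}\label{bch}
|w*w'-w-w'|\leq C|w||w'|,\qquad|w'*(-w)|\leq C|w'-w|.
\end{equation}
We also assume that $\exp$ is a diffeomorphism on a ball containing all these products.

For $x\in X$, let $\mu_x$ be the pullback of $\mu$ under the local diffeomorphism $w\mapsto\exp(w)x$. We do not require this map to be injective. Near the origin:
\begin{itemize}
\item $\mu_{\exp(w)x}$ is the image of $\mu_x$ under $w'\mapsto w'*(-w)$;
\item if $\mu$ is tame, $\mu_{hx}$ is the image under $\Ad(h)$ of $\rho_h(\exp(w)x)\,d\mu_x(w)$;
\item $m_x=J(w)\,dw$, where $J$ is smooth, independent of $x$, and $J(0)=1$.
\end{itemize}
For two finite measures $\mu,\mu'$ and $F\geq0$ supported in $X\times B_{4r_0}$,
\begin{equation}\label{fubini}
\iint F(x,w)\,d\mu'_x(w)\,d\mu(x)=\iint F(\exp(w)y,-w)\,d\mu_y(w)\,d\mu'(y).
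\end{equation}
Indeed, both sides are integrals against the pullback of $\mu\times\mu'$ under $(x,w)\mapsto(x,\exp(w)x)$.

\begin{lem}\label{transport}
For $0<t\leq R\leq4r_0$, every probability measure $\mu$, and every Borel $F\geq0$ on $X$,
$$\int\frac1{\mu_x(B_t)}\int_{B_R}F(\exp(w)x)\,d\mu_x(w)\,d\mu(x)\leq C(R/t)^D\int F\,d\mu.$$
\end{lem}

\begin{proof}
By \eqref{fubini}, the left side equals
$$\int F(y)\int_{B_R}\frac{d\mu_y(w)}{\mu_{\exp(w)y}(B_t)}\,d\mu(y).$$
By \eqref{bch} we may partition $B_R$ into at most $C(R/t)^D$ Borel sets $Q$ such that $w'*(-w)\in B_t$ for all $w,w'\in Q$. For $w\in Q$ we have $\mu_{\exp(w)y}(B_t)\geq\mu_y(Q)$. So each $Q$ contributes at most $1$ to the inner integral.
\end{proof}

\subsection{Sceneries.}
For $0<r\leq r_0$, let $M_{x,r}$ be the image of $r^{-D}\mu_x|_{B_{r_0}}$ under $w\mapsto w/r$. When it is nonzero, we call
$$\nu_{x,r}=[M_{x,r}]\in\cZ$$
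the {\em scenery} of $\mu$ at $x$ and scale $r$. Note that $S_R\nu_{x,r}=\nu_{x,r/R}$ for $R\geq1$.

Applying Lemma \ref{transport} with $F=1$ to dyadic shells gives, for $R\geq1$,
\begin{equation}\label{tail}
\int\frac1{\mu_x(B_r)}\int_{Rr<|w|\leq4r_0}\varphi(w/r)\,d\mu_x(w)\,d\mu(x)\leq\frac CR.
\end{equation}
In particular, the mean of $\int_{|w|>R}\varphi\,d\nu_{x,r}$ is at most $C/R$. So the laws of $\nu_{x,r}$, for $x$ distributed according to $\mu$, form a tight family on $\cZ$. This is uniform in $\Gamma$, $\mu$ and $r$.

\section{Outline of the proof of the singular case.}\label{sec:outline}

The theorems will follow easily from the next statement.

\begin{prop}\label{prop:key}
There is $\kappa>0$, depending only on $G$, $H$ and $\lambda$, with the following property. If $\Gamma$ satisfies {\rm(G1)}, then every tame, diffuse, singular probability measure on $X$ has defect at least $\kappa$.
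\end{prop}

\subsection{Limit laws.}\label{limitlaws}
Suppose this is false. Then there are lattices $\Gamma_n$ satisfying (G1) with the same $\lambda$, and tame, diffuse, singular probability measures $\mu^{(n)}$ on $X_n=G/\Gamma_n$, whose defects tend to zero. By \eqref{subadd}, $\|h\mu^{(n)}-\mu^{(n)}\|\to0$ for every $h$. We keep this sequence fixed until the end of \S\ref{sec:gap}, and usually write $\mu$ and $X$ for $\mu^{(n)}$ and $X_n$.

By singularity there are a compact set $K_n$, an open set $U_n$, and a number $0<\varrho_n\leq r_0/n$ with
\begin{equation}\label{Un}
\mu^{(n)}(K_n)\geq1-\frac1n,\qquad\bar m(U_n)\leq\frac1n,\qquad\exp(B_{n\varrho_n})K_n\subset U_n.
\end{equation}
Let $\mathcal L_n$ be the set of laws of $\nu_{x,r}$, where $x$ has distribution $\mu^{(n)}$ and $r$ is an independent random variable with values in $(0,\varrho_n]$. A {\em limit law} is an element of
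$$\bigcap_N\overline{\bigcup_{n\geq N}\mathcal L_n}.$$
By tightness the set of limit laws is compact. It is mapped into itself by $S_R$ for $R\geq1$. When discussing a particular limit law, we pass to a subsequence of laws in $\mathcal L_n$ converging to it, and write $\E$ for the expectation over $(x,r)$.

\begin{propA}
Every limit law is admissible.
\end{propA}

\begin{propB}
There is a limit law for which $\nu(\h)=0$ with positive probability.
\end{propB}

\begin{propC}
No limit law has an atom at $\Leb$.
\end{propC}

Proposition A uses almost invariance and tameness. Diffuseness is used only in Proposition B. Singularity and the spectral gap are used only in Proposition C.

\subsection{Proof of Proposition \ref{prop:key}.}
Let $P$ be given by Proposition B. By Proposition A and Proposition \ref{prop:class}, $S_R\nu\to\Leb$ on a set of $P$-measure $p>0$. Let $P'$ be a limit point of $S_RP$ as $R\to\infty$. It is a limit law, and it gives measure at least $p$ to each closed ball around $\Leb$. So $P'(\{\Leb\})\geq p$, contradicting Proposition C. \qed

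\section{Limit laws are admissible.}\label{sec:limit}

\subsection{Approximate equivariance.}
Let $(x,r)$ be as in \S\ref{limitlaws}.

\begin{lem}\label{approx}
For every $R\geq 1$ and $h\in H$, the quantities
$$\sup_{|w|\leq R}\dist(\nu_{\exp(rw)x,r},T_w\nu_{x,r})\qquad\mbox{and}\qquad\dist(\nu_{hx,r},h\nu_{x,r})$$
tend to zero in probability as $n\to\infty$.
\end{lem}

\begin{proof}
Let $\tilde\mu$ be the image of $\mu_x/\mu_x(B_r)$ under $w\mapsto w/r$. Then $\tilde\mu(B_1)=1$, and $\tilde\mu(B_{R'})$ is bounded in probability for each $R'$, by Lemma \ref{transport}.

The first two measures are normalized images of restrictions of $\tilde\mu$ to subsets of $B_{4r_0/r}$, under the maps
$$w'\mapsto r^{-1}\bigl((rw')*(-rw)\bigr)=w'-w+O(rR|w'|)\qquad\mbox{and}\qquad w'\mapsto w'-w.$$
For large $n$, both maps change $\varphi$ by a factor of at most $C_R$. So the normalizing constants are at least $1/C_R$. By \eqref{tail}, the region $|w'|>R'$ contributes an amount whose mean is at most $C_R/R'$. On $B_{R'}$ the two maps differ by $O(rRR')$. Let $n\to\infty$, and then $R'\to\infty$.

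On $hB_{R'}$, the last two measures are proportional to the images under $\Ad(h)$ of $\rho_h(\exp(rw)x)\,d\tilde\mu(w)$ and of $\tilde\mu$. By Lemma \ref{transport},
$$\E\int_{B_{R'}}|\rho_h(\exp(rw)x)-1|\,d\tilde\mu(w)\leq CR'^D\|h^{-1}\mu-\mu\|\longrightarrow0.$$
Outside $hB_{R'}$, both measures have mean $\varphi$-mass at most $C_h/R'$. This follows from \eqref{tail}, because the law of $hx$ is at most $e^{c|h|}\mu$. Again let $n\to\infty$ and then $R'\to\infty$.
\end{proof}

\subsection{Proof of Proposition A}
Let $P$ be a limit law.

For $Y\in\h$, tameness gives $\exp(rY)\mu\leq(1+O(r))\mu$. In the rescaled coordinates $\exp(rY)$ acts by $w\mapsto w+Y+O(r|w|)$. So, for each nonnegative $f\in C_c(\g)$,
$$\int f(w+Y)\,d\nu_{x,r}\leq\int f\,d\nu_{x,r}+o(1),$$
uniformly in $x$. Passing to the limit, for $Y$ and $-Y$ and countably many $f$ and $Y$, gives (P1).

The laws of $hx$ and of $x$ differ by $o(1)$ in total variation. Together with Lemma \ref{approx}, this gives (P2).

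Both sides of (P3) are integrals of $F$ against measures on $\cZ$. So we may assume that $F$ is bounded and Lipschitz. The function
$$\Lambda(\nu)=\frac1{\nu(B_t)}\int_{|w|<2R}F(T_w\nu)\,d\nu(w)$$
is lower semicontinuous on $\cZ$. Let $\Lambda_n$ be the random variable obtained from $\Lambda(\nu_{x,r})$ by replacing $T_w\nu_{x,r}$ with $\nu_{\exp(rw)x,r}$. Lemma \ref{transport} gives
$$\E\Lambda_n\leq C(R/t)^D\,\E F(\nu_{x,r}).$$
The ratio $\nu_{x,r}(B_{2R})/\nu_{x,r}(B_t)$ is bounded in probability, so $\Lambda_n-\Lambda(\nu_{x,r})\to0$ in probability, by Lemma \ref{approx}. Hence $\int\min(\Lambda,N)\,dP\leq C(R/t)^D\int F\,dP$ for every $N$. This gives (P3). \qed

\section{Diffuse measures have positive transversal dimension.}\label{sec:dim}

In this section $\mu$ is a tame, diffuse probability measure, and $x$ lies in its support.

\subsection{Transversal measures.}
Choose $s_x>0$, measurably in $x$, so that $(h,v)\mapsto h\exp(v)x$ is injective on $O_{2s_x}\times V_{2s_x}$. For a Borel set $E\subset V_{s_x}$, the measure $\beta(F)=\mu(F\exp(E)x)$ on $O_{2s_x}$ satisfies $\beta(hF)\leq e^{c|h|}\beta(F)$ whenever both sides are defined. So the functions $\psi(g)=\beta(gO_\eta)/\vol(O_\eta)$ satisfy $\psi(hg)\leq e^{c|h|}\psi(g)$. Letting $\eta\to0$, we see that $\beta$ has a continuous density with the same property. Let $\tau_x(E)$ be its value at the identity. Then
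\begin{equation}\label{product}
e^{-cs}\vol(F)\,\tau_x(E)\leq\mu(F\exp(E)x)\leq e^{cs}\vol(F)\,\tau_x(E)\qquad(F\subset O_s,\ s\leq s_x).
\end{equation}
Thus $\tau_x$ is a finite measure on $V_{s_x}$, which charges every $V_t$. It has no atom at $0$, since $\mu$ is diffuse. For small $t$ we have $\exp(B_t)\subset O_{Ct}\exp(V_{Ct})$, and so
\begin{equation}\label{ball}
\mu_x(B_t)\leq Ct^k\tau_x(V_{Ct}).
\end{equation}

\begin{lem}\label{equivariance}
Fix $h\in H$, and let $\sigma$ be the image of $\tau_{hx}$ under $\Ad(h^{-1})$. For every $x$, each of $\sigma$ and $\tau_x$ is bounded near $0$ by a multiple of the other. For $\mu$-almost every $x$ there is $C_1=C_1(x)\geq 1$ so that
$$|\sigma-\rho_h(x)\tau_x|(V_t)=o(\tau_x(V_{C_1t}))\qquad(t\to0).$$
\end{lem}

\begin{proof}
For $E\subset V_t$ put $W=O_t\exp(E)x$. Then $hW=(hO_th^{-1})\exp(hE)hx$. As $H$ is unimodular, \eqref{product} gives
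$$\mu(W)=(1+O(t))\vol(O_t)\tau_x(E),\qquad\mu(hW)=(1+O(t))\vol(O_t)\sigma(E).$$
The first assertion follows by tameness.

Next, $\mu(hW)-\rho_h(x)\mu(W)=\int_W(\rho_h-\rho_h(x))\,d\mu$. In a fixed coordinate chart, $O_t\exp(V_t)x$ lies in a Euclidean ball centered at $x$, which in turn lies in $O_{C_1t}\exp(V_{C_1t})x$. By the Besicovitch differentiation theorem \cite[Chapter 2]{Mattila}, for almost every $x$ the integral is $o(t^k\tau_x(V_{C_1t}))$, uniformly in $E$. Divide by $\vol(O_t)$.
\end{proof}

\subsection{Measures on projective space.}
There is no $H$-invariant probability measure on $\mathbb P(V)$; this is Furstenberg's lemma \cite{Furstenberg}. Indeed, every trajectory of a unipotent flow on $\mathbb P(V)$ converges to a fixed point. By Poincar\'e recurrence, an invariant measure would be carried by $H$-fixed lines, and there are none.

By weak compactness, there are therefore a finite set $Q\subset H$ and $c_0>0$ such that
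\begin{equation}\label{furst}
\max_{h\in Q}\|hp-p\|\geq c_0
\end{equation}
for every probability measure $p$ on $\mathbb P(V)$. Let $A\geq 1$ bound the norms of $\Ad(h^{\pm1})$ on $V$ for $h\in Q$. Fix $\theta>0$ with $2(A^{2\theta}-1)\leq c_0/2$.

\begin{lem}\label{dimension}
Suppose that $\|h\mu-\mu\|<c_0/4$ for all $h\in Q$. Then, on a set of $x$ of measure at least $1/2$, we have $\mu_x(B_t)=O(t^{k+\theta})$ as $t\to0$.
\end{lem}

\begin{proof}
Let $L$ be the set of $x$ for which $t^{-\theta}\tau_x(V_t)$ is unbounded as $t\to0$. It is $H$-invariant, by Lemma \ref{equivariance}. By \eqref{ball} it suffices to show that $\mu(L)<1/2$. Suppose not. We shall attach to each $x\in L$ a distribution of directions, in an almost equivariant way, and contradict \eqref{furst}.

{\em A slowly varying majorant.} For $x\in L$ and $t\leq s_x$ put
$$N_x(t)=\sup_{t\leq s\leq s_x}(t/s)^\theta\tau_x(V_s),$$
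and put $N_x(t)=N_x(s_x)$ for $t>s_x$. Then
\begin{equation}\label{slow}
\tau_x(V_t)\leq N_x(t)\leq N_x(t')\leq(t'/t)^\theta N_x(t)\qquad(t\leq t'),
\end{equation}
and $t^\theta=o(N_x(t))$ as $t\to0$.

The function $s^{-\theta}\tau_x(V_s)$ is upper semicontinuous and unbounded. Taking the points where it attains its maximum on intervals $[t',s_x]$, we find arbitrarily small $t$ with $N_x(t)=\tau_x(V_t)$. For these $t$,
$$\int_{V_t\setminus\{0\}}\frac{d\tau_x(v)}{N_x(|v|)}\geq1,$$
because $\tau_x$ has no atom at $0$. The tails of this integral thus do not tend to zero, so the integral is infinite.

For $a>0$ put
$$k_{x,a}(v)=\frac1{N_x(\max(|v|,a))},\qquad\zeta_{x,a}=k_{x,a}\,\tau_x.$$
As $a\to0$, the total mass of $\zeta_{x,a}$ tends to infinity, while its mass outside any fixed $V_b$ stays bounded. Let $p_{x,a}$ be the image of $\zeta_{x,a}/\|\zeta_{x,a}\|$ in $\mathbb P(V)$.

{\em Comparison of $x$ and $hx$.} Fix $h\in Q$ and a typical $x\in L$. Write $\rho=\rho_h(x)$, and let $\sigma$ be as in Lemma \ref{equivariance}. By that lemma and \eqref{slow},
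$$\tau_{hx}(V_s)\leq\sigma(V_{As})\leq(\rho A^\theta+o(1))N_x(s)\qquad(s\to0).$$
We have $(t/s)^\theta N_x(s)\leq N_x(t)$ for $s\geq t$, and the values of $s$ bounded away from zero contribute only $O(t^\theta)$ to $N_{hx}(t)$. It follows that
$$N_{hx}(t)\leq(\rho A^\theta+o(1))N_x(t)\qquad(t\to0).$$
The same argument, applied to $h^{-1}$ at $hx$, gives $N_x(t)\leq(\rho^{-1}A^\theta+o(1))N_{hx}(t)$.

The image of $\zeta_{hx,a}$ under $\Ad(h^{-1})$ is $k'\sigma$, where $k'(v)=k_{hx,a}(hv)$. Let $0<\eta<1$. By the preceding bounds and \eqref{slow}, there is $b>0$ so that for $a<b$,
$$|\rho k'-k_{x,a}|\leq(A^{2\theta}-1+\eta)\,k_{x,a}\quad\mbox{on }V_b.$$
We may also assume that $C_1b\leq s_x$ and that $|\sigma-\rho\tau_x|(V_t)\leq\eta\,\tau_x(V_{C_1t})$ for $t\leq b$.

The function $k_{x,a}$ is continuous, radial and nonincreasing, so its superlevel sets in $V_b$ are balls. Integrating the last inequality over the levels gives
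$$\int_{V_b}k_{x,a}\,d|\sigma-\rho\tau_x|\leq\eta\int k_{x,a}(v/C_1)\,d\tau_x(v)\leq\eta\,C_1^\theta\|\zeta_{x,a}\|.$$
Now write $k'\sigma-\zeta_{x,a}=k'(\sigma-\rho\tau_x)+(\rho k'-k_{x,a})\tau_x$ on $V_b$. Letting $a\to0$ and then $\eta\to0$, we get
$$\limsup_{a\to0}\frac{\|k'\sigma-\zeta_{x,a}\|}{\|\zeta_{x,a}\|}\leq A^{2\theta}-1.$$
After normalizing, this gives $\limsup_{a\to0}\|p_{hx,a}-hp_{x,a}\|\leq c_0/2$.

{\em Averaging.} Put $p_a=\mu(L)^{-1}\int_Lp_{x,a}\,d\mu(x)$. Since $L$ is invariant, Fatou's lemma gives, for each $h\in Q$,
$$\limsup_{a\to0}\|hp_a-p_a\|\leq\frac{c_0}2+\frac{\|h\mu-\mu\|}{\mu(L)}<c_0.$$
This contradicts \eqref{furst}.
\end{proof}

\subsection{Proof of Proposition B}
Take $n$ so large that Lemma \ref{dimension} applies to $\mu=\mu^{(n)}$. Put $f_x(j)=-\log_2\mu_x(B_{2^{-j}})$. By \eqref{ball}, $\liminf_jf_x(j)/j\geq k$ for almost every $x$. On a set of measure at least $1/2$, this lower limit is at least $k+\theta$.

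Fix $j_0$ with $2^{-j_0}\leq\varrho_n$. Take $r=2^{-j}$, where $j$ is uniform among the integers in $[j_0,j_0+N)$. For an integer $l\geq1$ put
$$I_l=f_x(j+l)-f_x(j)=\log_2\frac{\nu_{x,r}(B_1)}{\nu_{x,r}(B_{2^{-l}})}\geq0.$$
The sum over $j$ telescopes. So Fatou's lemma gives $\liminf_{N\to\infty}\E I_l\geq l(k+\theta/2)$. Choose $N=N(n)$ so that
$$\E I_l\geq l(k+\theta/3)\qquad\mbox{for all }l\leq n.$$
By Lemma \ref{transport}, $\E2^{I_l}\leq C2^{Dl}$, and hence $\E I_l^2\leq Cl^2$. The Cauchy--Schwarz inequality now shows that $I_l\geq l(k+\theta/4)$ with probability at least $p_0$, where $p_0>0$ is independent of $n$ and of $l\leq n$.

Let $P$ be a limit law obtained from these choices. The set
$$\mathcal C_l=\bigl\{\nu\in\cZ:\nu(\{|w|<2^{-l}\})\leq2^{-l(k+\theta/4)}\nu(B_1)\bigr\}$$
is closed, so $P(\mathcal C_l)\geq p_0$ for every $l$. Hence, with probability at least $p_0$, $\nu$ lies in infinitely many $\mathcal C_l$.

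If $\nu$ is $\h$-invariant and $\nu(\h)>0$, then $\nu|_\h$ is a positive multiple of $k$-dimensional Lebesgue measure. Such a $\nu$ lies in only finitely many $\mathcal C_l$. By (P1), we conclude that $\nu(\h)=0$ with probability at least $p_0$. \qed

\section{Lebesgue sceneries are excluded by the spectral gap.}\label{sec:gap}

We prove Proposition C. Suppose that $P$ is a limit law with $P(\{\Leb\})=p>0$. We write $\E_r$ for the expectation over $r$ alone.

\subsection{Sceneries at Haar-random points.}
By \eqref{fubini}, for every bounded Borel function $\Phi$ on $X$,
\begin{equation}\label{unfold}
\int\|M_{y,r}\|_\varphi\,\Phi(y)\,dm(y)=\int\!\!\int_{|w|\leq r_0/r}\Phi(\exp(rw)x)\,\varphi(w)J(rw)\,dw\,d\mu(x).
\end{equation}
Put $\tilde P=\int T_wP\,\varphi(w)\,dw$, so that $\tilde P(\{\Leb\})\geq p$. By \eqref{unfold} and Lemma \ref{approx}, for every bounded continuous $F$ on $\cZ$,
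\begin{equation}\label{haarlimit}
\E_r\int\|M_{y,r}\|_\varphi\,F(\nu_{y,r})\,dm(y)\longrightarrow\int F\,d\tilde P.
\end{equation}
By \eqref{unfold} and \eqref{Un},
\begin{equation}\label{concentration}
\E_r\int_{X\setminus U_n}\|M_{y,r}\|_\varphi\,dm(y)\leq C\Bigl(\frac1n+\int_{|w|>n}\varphi\Bigr)\longrightarrow0.
\end{equation}

Finally, for each $h\in H$,
\begin{equation}\label{haarequiv}
\E_r\int\|M_{hy,r}-\Ad(h)_*M_{y,r}\|_\varphi\,dm(y)\longrightarrow0.
\end{equation}
Indeed, there is $b=b(h)>0$ such that neither measure is affected by the truncation on $B_{b/r}$. There the difference is the image under $\Ad(h)$ of $(\rho_h(\exp(rw)y)-1)\,dM_{y,r}(w)$. By \eqref{fubini}, its contribution is at most $C_h\|h^{-1}\mu-\mu\|$. By \eqref{fubini} and the invariance of $m$, the complement of $B_{b/r}$ contributes at most $C_hr$.

\subsection{Almost invariant densities.}
For $K\geq1$, define
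$$F_K(\nu)=\max(0,1-K\dist(\nu,\Leb)),\qquad\Psi(M)=\|M\|_\varphi F_K([M]),\qquad\Psi(0)=0.$$
Since $\|M\|_\varphi\|[M]-[M']\|_\varphi\leq2\|M-M'\|_\varphi$, the function $\Psi$ is $(1+2K)$-Lipschitz for $\|\cdot\|_\varphi$. Put
$$f_n(y)=\E_r\Psi(M_{y,r}).$$
By \eqref{haarlimit} and \eqref{concentration}, the integrals $\int f_n\,dm$ converge to a number in $[p,1]$, and $\int_{X\setminus U_n}f_n\,dm\to0$.

The function $a_h(\nu)=\|\Ad(h)_*\nu\|_\varphi$ is bounded and continuous on $\cZ$. We have $a_h(\Leb)=1$, because $\det\Ad(h)=1$. By \eqref{haarequiv} and \eqref{haarlimit},
$$\limsup_n\int|f_n(hy)-f_n(y)|\,dm(y)\leq e_K(h):=\int|a_h(\nu)F_K(h\nu)-F_K(\nu)|\,d\tilde P(\nu).$$
As $K\to\infty$, the function $F_K$ decreases to the indicator function of $\{\Leb\}$. So the last integrand tends to zero at every $\nu$, and it is bounded uniformly for $h\in\Omega$. Hence $\int_\Omega e_K\to0$.

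\subsection{The contradiction.}
Put $\xi_n=\sqrt{f_n}\in L^2(X,m)$. The norm of its projection onto the constants is
$$m(X)^{-1/2}\int\xi_n\,dm\leq\bar m(U_n)^{1/2}\|\xi_n\|+\Bigl(\int_{X\setminus U_n}f_n\,dm\Bigr)^{1/2}\longrightarrow0.$$
Also $\|h\xi_n-\xi_n\|^2\leq\|hf_n-f_n\|_{L^1}$. By (G1) and Fatou's lemma,
$$\lambda p\leq\limsup_n\int_\Omega\|hf_n-f_n\|_{L^1}\,dh\leq\int_\Omega e_K(h)\,dh.$$
This is false for large $K$. Proposition C is proved, and with it Proposition \ref{prop:key}. \qed

\section{Proofs of the theorems.}\label{sec:final}

\subsection{Proof of Theorem \ref{thm:general}.}
Let $(Y,\beta)$ be either $(X,m)$, or an $H$-orbit with its invariant measure, and suppose that $L^2_0(Y)$ has gap $\lambda$. For $f\in L^1(Y)$, let $\bar f$ be the mean of $f$, or $0$ if $\beta(Y)=\infty$. Applying \eqref{gap} to the indicator function of a set $W$ of finite measure gives
$$\Def(1_W\beta)\geq\lambda\beta(W)\Bigl(1-\frac{\beta(W)}{\beta(Y)}\Bigr)\geq\frac\lambda2\|1_W-\overline{1_W}\|_{L^1}.$$
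Integrating over the superlevel sets of a function $f\geq0$, we obtain
\begin{equation}\label{cheeger}
\|f-\bar f\|_{L^1}\leq\frac2\lambda\Def(f\beta).
\end{equation}

By \eqref{smoothing} we may assume that $\mu$ is tame. Decompose it as in \S\ref{tame}, and split the first part further into its restrictions to single orbits. The defects of all these pieces add up to $\Def(\mu)$.

By Proposition \ref{prop:key}, the diffuse singular piece has mass at most $\Def(\mu)/\kappa$; we discard it. To the absolutely continuous piece we apply \eqref{cheeger} and (G1). If $\mu$ is diffuse there are no other pieces. Otherwise, each piece carried by an orbit is quasi-invariant, hence absolutely continuous on that orbit, and we apply \eqref{cheeger} and (G2).

This gives an invariant measure $\mu''$ of the required form, except that it need not have mass one, with
$$\|\mu-\mu''\|\leq(\kappa^{-1}+2\lambda^{-1})\Def(\mu).$$
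It is a multiple of $\bar m$ if $\mu$ is diffuse. Normalizing $\mu''$, or replacing it by $\bar m$ if it is zero, at most doubles the distance. \qed

\subsection{Proof of Theorem \ref{thm:main}.}
By \S\ref{assumptions}, the centralizer of $\h$ in $\g$ is trivial. For such $H$ and for congruence lattices, the following two facts are proved in \cite[Proposition 6.1, and Lemma 6.7.1 with the remark after it]{EMV}, where we use the numbering of the arXiv version.
\begin{itemize}
\item For every $x\in X$, the representation of $H$ on $L^2_0(H/H_x)$ has a spectral gap.
\item For every closed connected orbit of an intermediate group, and in particular for $X$, the representation of $H$ on $L^2_0$ of that orbit has a spectral gap.
\end{itemize}
In both cases the gap depends only on $G$ and $H$. There, a spectral gap means that convolution with some compactly supported probability measure has norm less than one. By \eqref{subadd} and the Cauchy--Schwarz inequality, this implies \eqref{gap}. So (G1) and (G2) hold with $\lambda$ depending only on $G$ and $H$, and Theorem \ref{thm:general} applies. \qed

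\subsection{Proof of Corollary \ref{cor}.}
(1) The decomposition of $\mu$ splits $L^2(\mu)$ into invariant subspaces. The absolutely continuous part and the single orbits are covered by (G1) and (G2). Let $\xi$ be a unit vector in the remaining subspace. The probability measure $\mu_1=|\xi|^2\mu$ is diffuse and singular, so $\|\mu_1-\bar m\|=2$. On the other hand $\|h\mu_1-\mu_1\|\leq2\|h\xi-\xi\|$. Theorem \ref{thm:general} therefore bounds $\int_\Omega\|h\xi-\xi\|\,dh$ from below, as required.

(2) The Laplacian of a hyperbolic orbifold of finite volume has a spectral gap. So some tensor power of $L^2_0(X)$ is tempered, and remains so on restriction to $H$. This gives (G1).

Since $\Gamma$ is not arithmetic, there are only finitely many $H$-orbits of finite volume \cite{BFMS,MM}, and each of them has a gap. By \cite[Theorem 1.2]{Solan}, there is $\varepsilon>0$ such that every stabilizer $H_x$ which is not a lattice has critical exponent $\delta\leq1-\varepsilon$. The bottom of the spectrum of the corresponding hyperbolic surface is $\delta(1-\delta)$ if $\delta\geq1/2$, and $1/4$ otherwise \cite{Sullivan}. It is thus bounded away from zero, which gives (G2). Now apply Theorem \ref{thm:general}. \qed

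\end{document}
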